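\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\iv}{^{-1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Aspherical manifolds with Euclidean isoperimetric inequalities and unsolvable conjugacy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $k$ there is a closed aspherical manifold whose fundamental group is a subgroup of $\SL_n(\Z)$ with unsolvable conjugacy problem, and whose universal cover satisfies the Euclidean isoperimetric inequalities in all dimensions up to $k$. In particular, a torsion-free linear group can have quadratic Dehn function and unsolvable conjugacy problem.
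\end{abstract}

\section{Introduction}

A metric space $X$ is called {\em Lipschitz $k$-connected} if there is a constant $C$ such that, for $0\le j\le k$, every $L$-Lipschitz map from the unit sphere $S^j$ to $X$ extends to a $CL$-Lipschitz map of the unit ball $D^{j+1}$. We say that $X$ satisfies the {\em Euclidean isoperimetric inequality in dimension $j$} if every $j$-cycle of mass $V$ bounds a $(j+1)$-chain of mass at most $CV^{(j+1)/j}$. Here cycles and chains are integral currents. Complete CAT(0) spaces have these properties in all dimensions. If the universal cover of a closed Riemannian manifold is Lipschitz $1$-connected, then the Dehn function of its fundamental group is at most quadratic.

Olshanskii and Sapir \cite{OS04,OS05} showed that solvability of the conjugacy problem can be preserved, and in many cases gained, by an embedding into a finitely presented group. It is natural to ask which geometric conditions on a finitely presented group force this problem to be solvable. It is solvable in hyperbolic, CAT(0) and biautomatic groups, and in 1994 Rips asked whether a quadratic Dehn function is enough. Olshanskii and Sapir gave a positive answer for a wide class of multiple HNN extensions of free groups \cite{OS06}. Later they answered the general question negatively by a long argument with $S$-machines \cite{OS20}.

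The group of \cite{OS20} has a proper power among its defining relators, and its presentation is far from aspherical. So one could still hope for a positive answer for torsion-free groups, for linear groups, for groups with a finite classifying space, or for groups that also have good fillings in a few more dimensions. We shall show that all these assumptions together are not enough.

\begin{theorem}\label{th1}
For every $k\ge1$ there is a closed aspherical Riemannian manifold $N$ with the following properties.

(1) The conjugacy problem in $G=\pi_1(N)$ is unsolvable. Moreover, the conjugacy class of one fixed element is not recursive.

(2) The universal cover of $N$ is Lipschitz $k$-connected and satisfies the Euclidean isoperimetric inequalities in dimensions $1,\dots,k$. The Dehn function of $G$ is quadratic.

(3) The group $G$ is torsion-free and embeds into $\SL_n(\Z)$ for some $n$.
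\end{theorem}

Thus no finite number of Euclidean isoperimetric inequalities implies solvability of the conjugacy problem. The proof does not use \cite{OS20}, so the case $k=1$ is also a short independent solution of Rips' problem.

\begin{remark}
The manifold depends on $k$. We do not construct one group that has these filling properties in all dimensions, and we do not settle the conjugacy problem for automatic groups.
\end{remark}

Theorem \ref{th1} is deduced from an embedding theorem. As in \cite{OS04}, a subgroup $\Gamma$ is {\em Frattini embedded} in $G$ if any two elements of $\Gamma$ that are conjugate in $G$ are conjugate in $\Gamma$.

\begin{theorem}\label{th2}
Let $B$ be a closed Riemannian manifold with Lipschitz $k$-connected universal cover, and let $\Gamma=\Z^m\rtimes\pi_1(B)$ be any semidirect product. Then $\Gamma$ is Frattini embedded in the fundamental group of a closed Riemannian manifold $N$ with Lipschitz $k$-connected universal cover. If $B$ is aspherical, then so is $N$. If $\pi_1(B)$ is linear over $\Z$, then so is $\pi_1(N)$.
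\end{theorem}

\begin{remark}
The proof joins two known ideas. Bogopolski, Martino and Ventura \cite{BMV} used Mihailova's subgroups \cite{Mih} to construct $\Z^4$-by-free groups with unsolvable conjugacy problem; Lemma \ref{lm1} is a version of their example. Gromov \cite{Gr} observed that higher-rank analogues of Sol have quadratic Dehn function; see also \cite{Dr,LP}. Young \cite{Y} proved that these Lie groups are highly Lipschitz connected, and we follow him in using Whitney decompositions. Cornulier and Tessera \cite{CT} used such contractions to embed solvable Baumslag--Solitar groups into metabelian groups with quadratic Dehn function. The new points here are that the contractions can absorb an arbitrary additional linear monodromy (Lemma \ref{lm5}), and that they can be adjoined without merging conjugacy classes (Lemma \ref{lm7}).
\end{remark}

\section{Proofs}

All manifolds are connected. We start with the source of unsolvability.

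\begin{lemma}\label{lm1}
There are a closed orientable hyperbolic surface $\Sigma$ and a semidirect product $\Z^4\rtimes\pi_1(\Sigma)$ in which some conjugacy class is not recursive.
\end{lemma}

\proof Let $\Pi=\langle a,b\mid r_1,\dots,r_l\rangle$ be a group with unsolvable word problem. Identify the free group $F=F(a,b)$ with the subgroup of $\SL_2(\Z)$ generated by
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$,
and let $R$ be the kernel of $F\to\Pi$. Let $H\le F\times F$ be generated by the pairs $(a,a)$, $(b,b)$ and $(r_j,1)$. Then $gh\iv\in R$ for every $(g,h)\in H$. Also $H$ contains all pairs $(gr_jg\iv,1)$, so it contains $R\times\{1\}$.

The group $H$ acts on the additive group $\Z^4$ of integer $2\times2$ matrices by $T\mapsto gTh\iv$. By the previous paragraph, the orbit of the identity matrix $I$ is $R$. The fundamental group of the surface $\Sigma$ of genus $l+2$ maps onto a free group of rank $l+2$, and hence onto $H$. In the resulting semidirect product, the conjugacy class of $I\in\Z^4$ is its $H$-orbit. So a word in $a,b$ is trivial in $\Pi$ if and only if its matrix is conjugate to $I$.
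\endproof

Consider the following construction. Let $B$ be a closed Riemannian manifold with universal cover $Y$ and fundamental group $Q$, and let $\rho\colon Q\to\GL_m(\Z)$ be a homomorphism, $m\ge1$. Let $K$ be a totally real number field of degree $d\ge2$, with ring of integers $\OO$ and real embeddings $\sigma_1,\dots,\sigma_d$. Let $A$ be the group of totally positive units of $\OO$. Put
$$G=\OO^m\rtimes(A\times Q),$$
where $(\varepsilon,q)$ acts on $\OO^m$ by $w\mapsto\varepsilon\rho(q)w$.

By Dirichlet's unit theorem, the map $\lambda(\varepsilon)=(\log\sigma_i(\varepsilon))_i$ embeds $A$ as a lattice in the Euclidean space
$$E=\{t\in\R^d: t_1+\dots+t_d=0\}.$$
The map $w\mapsto(\sigma_i(w))_i$ embeds $\OO^m$ as a lattice in $V=(\R^m)^d$. We write points of $V$ as $v=(v_1,\dots,v_d)$ with $v_i\in\R^m$.

Choose a smooth Euclidean metric on the flat vector bundle over $B$ defined by $\rho$. It gives Euclidean norms $|\cdot|_y$ on $\R^m$, for $y\in Y$, such that $|\rho(q)u|_{qy}=|u|_y$. Let $W=Y\times E$ with the product metric. For $b=(y,t)\in W$ and $s\in E$ put
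$$|u|_{i,b}=e^{-t_i}|u|_y,\qquad b+s=(y,t+s).$$
Since $B$ is compact, there is $\kappa>0$ such that for all $b,b'\in W$ and $s\in E$,
\begin{equation}\label{e1}
|u|_{i,b'}\le e^{\kappa\,\dist(b,b')}|u|_{i,b},\qquad |u|_{i,b+s}=e^{-s_i}|u|_{i,b}.
\end{equation}
Finally, let $X=W\times V$ with the Riemannian metric
$$|db|^2+\sum_{i=1}^d|dv_i|_{i,b}^2.$$

\begin{lemma}\label{lm2}
The space $X$ is the universal cover of a closed Riemannian manifold with fundamental group $G$. This manifold is aspherical if $B$ is. If $Q$ is linear over $\Z$, then so is $G$.
\end{lemma}

\proof Let $(w,\varepsilon,q)\in G$ act on $X$ by
$$y\mapsto qy,\qquad t\mapsto t+\lambda(\varepsilon),\qquad v_i\mapsto\sigma_i(\varepsilon)\rho(q)v_i+\sigma_i(w).$$
This is an action by isometries, because $e^{-t_i-\log\sigma_i(\varepsilon)}\sigma_i(\varepsilon)=e^{-t_i}$. The group $A\times Q$ acts on $W$, and $\OO^m$ acts on $V$, freely, properly and cocompactly. Hence the same is true for the action of $G$ on $X$. The space $X$ is homotopy equivalent to $Y$, which gives the first two statements.

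The affine action on $\OO^m\cong\Z^{md}$ and the projection to $Q$ define a homomorphism $G\to\GL_{md+1}(\Z)\times Q$. It is injective, since $A$ acts faithfully on $\OO^m$.
\endproof

\begin{lemma}\label{lm3}
If points $(b,v)$ and $(b',v')$ of $X$ are at distance at most $r$, then $\dist(b,b')\le r$ and $|v_i-v_i'|_{i,b}\le re^{\kappa r}$ for every $i$.
\end{lemma}

\proof The projection $X\to W$ is $1$-Lipschitz. So along a shortest path $(b(\tau),v(\tau))$ between the two points we have $\dist(b,b(\tau))\le r$. By (\ref{e1}), $|\dot v_i(\tau)|_{i,b}\le e^{\kappa r}|\dot v_i(\tau)|_{i,b(\tau)}$. It remains to integrate.
\endproof

For $x$ in the open unit ball $U\subset\R^{j+1}$ put $\delta(x)=1-|x|$. The next lemma describes the Whitney partition of unity; see \cite[Chapter VI, \S1]{St}.

\begin{lemma}\label{lm4}
For every $k$ there are constants $\nu=\nu(k)$ and $C_0$ such that the following holds for $0\le j\le k$. There are points $p_1,p_2,\ldots\in S^j$ and a locally finite partition of unity $\mu_1,\mu_2,\dots$ on $U$, consisting of non-negative locally Lipschitz functions, such that

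(a) at every point of $U$ at most $\nu$ of the functions $\mu_a$ are non-zero;

(b) $|d\mu_a(x)|\le C_0/\delta(x)$ almost everywhere;

(c) if $\mu_a(x)>0$, then $|x-p_a|\le C_0\delta(x)$.
\end{lemma}

The following lemma is the main step. A naive filling of a sphere in $X$ is exponentially stretched in the directions $v_i$. We can shrink any one of these directions by raising $t_i$, but the condition $\sum t_i=0$ forces us to lower another coordinate. So we shall interpolate different $v_i$ at different places, in such a way that at each point some $v_i$ is locally constant and the corresponding $t_i$ can be lowered at no cost.

\begin{lemma}\label{lm5}
If $Y$ is Lipschitz $k$-connected and $d\ge\nu(k)$, then $X$ is Lipschitz $k$-connected.
\end{lemma}

\proof Let $0\le j\le k$, and let $f=(b,v_1,\dots,v_d)\colon S^j\to X$ be $L$-Lipschitz. The constants below do not depend on $f$ or $L$. The space $W=Y\times E$ is Lipschitz $k$-connected, so $b$ has a $C_1L$-Lipschitz extension $\bar b\colon D^{j+1}\to W$.

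1. Let $J_i=[\frac{i-1}d,\frac id]$ for $i=1,\dots,d$, and let $I_i$ be the closed middle third of $J_i$. Fix Lipschitz functions $\theta_i,\beta_i\colon[0,1]\to[0,1]$ as follows. The function $\theta_i$ is non-decreasing, equals $0$ to the left of $I_i$, and equals $1$ to the right of $I_i$. The function $\beta_i$ equals $1$ on $I_i$ and vanishes outside the interior of $J_i$. Define functions on $U$ by
$$c_0=0,\qquad c_a=\mu_1+\dots+\mu_a,$$
$$\omega_{ia}=\theta_i(c_a)-\theta_i(c_{a-1}),\qquad \psi_i=\max_a\beta_i(c_a).$$
Near any point there are only finitely many distinct functions $c_a$, so all these functions are locally Lipschitz. We have $\omega_{ia}\ge0$ and $\sum_a\omega_{ia}=1$, and $\omega_{ia}$ vanishes wherever $\mu_a$ does.

A non-negative function has zero derivative at those of its zeros where it is differentiable. So at almost every $x$, the derivatives $d\mu_a$ and $d\omega_{ia}$ vanish unless $\mu_a(x)>0$. By Lemma \ref{lm4}(a),(b), we get
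\begin{equation}\label{e2}
\sum_a|d\omega_{ia}|\le \frac{C_2}{\delta},\qquad |d\psi_i|\le\frac{C_2}{\delta}
\end{equation}
almost everywhere.

If $\psi_i(x)<1$, then none of the numbers $c_a(x)$ lies in the closed interval $I_i$. The same is then true at all points close to $x$. Therefore
\begin{equation}\label{e3}
\psi_i(x)<1\ \Longrightarrow\ \mbox{all $\omega_{ia}$ are constant in a neighborhood of $x$.}
\end{equation}

2. By Lemma \ref{lm4}(a), the sequence $c_a(x)$ takes at most $\nu-1$ different values in the open interval $(0,1)$. The interiors of the $J_i$ are disjoint, so at most $\nu-1\le d-1$ of the numbers $\psi_i(x)$ are non-zero. Hence $\sum_l(1-\psi_l)\ge1$ on $U$, and we can put
$$s_i=1-\frac{d\cdot(1-\psi_i)}{\sum_{l=1}^d(1-\psi_l)}.$$
Then $\sum_i s_i=0$, so $s=(s_1,\dots,s_d)$ is a map $U\to E$. Using (\ref{e2}), we have
\begin{equation}\label{e4}
|s|\le C_3,\qquad |ds|\le \frac{C_3}{\delta},\qquad s_i(x)=1\ \mbox{ if }\ \psi_i(x)=1.
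\end{equation}

3. Put $h=\kappa(C_0+1+C_1)$ and define $F\colon U\to X$ by
$$F(x)=\bigl(\bar b(x)+hL\delta(x)s(x),\ \bar v_1(x),\dots,\bar v_d(x)\bigr),$$
where
$$\bar v_i(x)=\sum_a\omega_{ia}(x)\,v_i(p_a).$$
This map is locally Lipschitz. If $x$ tends to a point $p\in S^j$, then $\delta(x)s(x)\to0$. Moreover, by Lemma \ref{lm4}(c), $\bar v_i(x)$ is a convex combination of values of $v_i$ at points that tend to $p$. So $F$ and $f$ together form a continuous map of the closed ball. Since $U$ is convex, it remains to bound the derivative of $F$ by a constant multiple of $L$ at almost every point.

By (\ref{e4}), the derivative of the $W$-component of $F$ has norm at most $(C_1+2hC_3)L$.

Consider the component $\bar v_i$ at a point $x$. If $\psi_i(x)<1$, then $d\bar v_i(x)=0$ by (\ref{e3}). Suppose that $\psi_i(x)=1$. Write $\delta=\delta(x)$, and choose $\hat x\in S^j$ with $|x-\hat x|=\delta$. If $\mu_a(x)>0$, then
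$$\dist(f(p_a),f(\hat x))\le(C_0+1)L\delta,\qquad \dist(\bar b(x),b(\hat x))\le C_1L\delta.$$
So Lemma \ref{lm3} and (\ref{e1}) give
$$|v_i(p_a)-v_i(\hat x)|_{i,\bar b(x)}\le(C_0+1)L\delta\,e^{hL\delta}.$$
Since $\sum_a d\omega_{ia}=0$, we have
$$d\bar v_i(x)=\sum_a\bigl(v_i(p_a)-v_i(\hat x)\bigr)\,d\omega_{ia}(x).$$
By (\ref{e2}), the norm of this derivative with respect to $|\cdot|_{i,\bar b(x)}$ is at most $C_2(C_0+1)Le^{hL\delta}$. But the metric of $X$ at $F(x)$ uses the norm attached to the point $\bar b(x)+hL\delta s(x)$. As $s_i(x)=1$, this norm equals $e^{-hL\delta}|\cdot|_{i,\bar b(x)}$. The exponential factors cancel, and we obtain the bound $C_2(C_0+1)L$.
\endproof

To pass to isoperimetric inequalities we need one more notion. A metric space has {\em finite Nagata dimension} if there are constants $c$ and $n$ with the following property: for every $r>0$ the space has a cover by sets of diameter at most $cr$, such that every subset of diameter at most $r$ meets at most $n$ members of the cover. Euclidean spaces and the hyperbolic plane have finite Nagata dimension, and the property is preserved by finite products \cite{LS}.

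\begin{lemma}\label{lm6}
If $Y$ has finite Nagata dimension, then so does $X$.
\end{lemma}

\proof The space $W$ has finite Nagata dimension. Let $c,n$ be its constants, fix $r>0$, and take the corresponding cover of $W$. Put $c'=\kappa(c+1)$. For each member $P$ of the cover, choose a point $b_P\in P$ and an orthonormal basis of $V$ made of orthonormal bases for the norms $|\cdot|_{i,b_P}$. Tile $V$ by half-open coordinate cubes of side $3re^{c'r}$. The sets $P\times T$, where $T$ runs over the cubes of the tiling associated with $P$, cover $X$.

A subset $S\subset X$ of diameter at most $r$ meets at most $n$ sets $P\times V$. Suppose that $(b,v)\in S$ and $b\in P$. By Lemma \ref{lm3} and (\ref{e1}), every $(b',v')\in S$ satisfies $|v_i-v'_i|_{i,b_P}\le re^{c'r}$. So, for this $P$, the set $S$ meets at most $2^{md}$ sets $P\times T$.

It remains to bound the diameter of $P\times T$. Each of its points is within distance $cr$ of $\{b_P\}\times T$. Two points of $\{b_P\}\times T$ can be joined by changing $v_1,\dots,v_d$ in turn. To change $v_i$, raise $t_i$ by $c'r$ and lower another coordinate of $t$ by the same amount, move $v_i$ along a segment, and then restore $t$. This takes a path of length at most $(2\sqrt2\,c'+3\sqrt m)r$. So the diameter is at most a constant multiple of $r$.
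\endproof

A unit of $\OO$ can be congruent to a rational integer other than $1$ modulo some $n\in\Z$. For this reason one field may not give a Frattini embedding, and we shall use two. Let $K_1,K_2$ be totally real fields of degrees $d_1,d_2$, with rings of integers $\OO_1,\OO_2$ and groups of totally positive units $A_1,A_2$. Put
\begin{equation}\label{e5}
G_2=(\OO_1^m\oplus\OO_2^m)\rtimes(A_1\times A_2\times Q).
\end{equation}
Here $Q$ acts on both summands through $\rho$, and $A_j$ acts by multiplication on $\OO_j^m$ and trivially on the other summand.

\begin{lemma}\label{lm7}
If $d_1$ and $d_2$ are coprime, then the map $(v,q)\mapsto((v,v),1,1,q)$ is a Frattini embedding of $\Gamma=\Z^m\rtimes_\rho Q$ into $G_2$.
\end{lemma}

\proof The map is clearly an injective homomorphism. Suppose that the image of $(v,q)$ is conjugated to the image of $(v',q')$ by an element $((w_1,w_2),\varepsilon_1,\varepsilon_2,p)$. Replacing $(v,q)$ by its conjugate under $p\in Q\le\Gamma$, we may assume that $p=1$. Then $q'=q$ and
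$$v'=\varepsilon_jv+(1-\rho(q))w_j\quad\mbox{in }\OO_j^m,\qquad j=1,2.$$
Let $M=\Z^m/(1-\rho(q))\Z^m$, and let $u,u'\in M$ be the images of $v,v'$. Then $u'\otimes1=u\otimes\varepsilon_j$ in $M\otimes\OO_j$. Let $n$ be the order of $u$ if this order is finite, and let $n=0$ otherwise.

Choose a $\Z$-basis of $\OO_j$ that starts with $1$, and let $a_j$ be the first coordinate of $\varepsilon_j$. Comparing coordinates in $M\otimes\OO_j\cong M^{d_j}$, we see that $u'=a_ju$ and that the other coordinates of $\varepsilon_j$ annihilate $u$. Hence $\varepsilon_j\equiv a_j$ modulo $n\OO_j$. The norm of $\varepsilon_j$ is $1$, so $a_j^{d_j}\equiv1\pmod n$. Also $a_1\equiv a_2\pmod n$, because $a_1u=a_2u$. Since $d_1$ and $d_2$ are coprime, it follows that $a_1\equiv1\pmod n$.

Thus $u'=u$, that is, $v'=v+(1-\rho(q))w$ for some $w\in\Z^m$. This element $w$ conjugates $(v,q)$ to $(v',q)$ in $\Gamma$.
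\endproof

{\em Proof of Theorem \ref{th2}.} We may assume that $m\ge1$. The totally real fields $K_1=\Q(\cos(2\pi/2^l))$ and $K_2=\Q(\cos(2\pi/3^l))$ have degrees $2^{l-2}$ and $3^{l-1}$. Choose $l$ so that both degrees are at least $\max(2,\nu(k))$.

Apply the construction to $B$, $\rho$ and $K_1$. By Lemmas \ref{lm2} and \ref{lm5}, we get a closed manifold $N_1$ with Lipschitz $k$-connected universal cover and fundamental group $G_1=\OO_1^m\rtimes(A_1\times Q)$. Apply the construction again, to $N_1$, the composite homomorphism $G_1\to Q\to\GL_m(\Z)$ and the field $K_2$. We get a closed manifold $N$ with Lipschitz $k$-connected universal cover. Its fundamental group $\OO_2^m\rtimes(A_2\times G_1)$ is the group (\ref{e5}), so $\Gamma$ is Frattini embedded in it by Lemma \ref{lm7}. The statements about asphericity and linearity follow from Lemma \ref{lm2}. \qed

\medskip

{\em Proof of Theorem \ref{th1}.} The hyperbolic plane is Lipschitz $k$-connected, as one sees by coning off spheres along geodesics. So Theorem \ref{th2} applies to the surface $B=\Sigma$ and the group $\Gamma$ of Lemma \ref{lm1}. It gives a closed aspherical manifold $N$ with Lipschitz $k$-connected universal cover $\widetilde N$. Since $\Gamma$ is finitely generated and Frattini embedded in $G=\pi_1(N)$, the conjugacy class of $I$ in $G$ is not recursive. This proves (1).

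By Lemma \ref{lm6}, applied twice, $\widetilde N$ has finite Nagata dimension. Basso, Wenger and Young \cite{BWY} proved that a complete Lipschitz $k$-connected metric space of finite Nagata dimension satisfies the Euclidean isoperimetric inequalities in dimensions $1,\dots,k$. So these inequalities hold in $\widetilde N$.

A loop of length $\ell$ in $\widetilde N$, parametrized with constant speed, is an $\ell$-Lipschitz map of $S^1$. It extends to a $C\ell$-Lipschitz map of the disc, which has area at most $\pi C^2\ell^2$. The Dehn function of $G$ is equivalent to the filling area function of $\widetilde N$ \cite{Br}, so it is at most quadratic. It is not subquadratic, because $G$ contains $\Z^2$ and hence is not hyperbolic. This proves (2).

The group $G$ is torsion-free since $N$ is a closed aspherical manifold. The group $\pi_1(\Sigma)$ is a subgroup of the reflection group of a right-angled hyperbolic pentagon \cite{Sc}, and the Tits representation embeds this reflection group into $\GL_5(\Z)$. So $G$ is linear over $\Z$ by Theorem \ref{th2}. Since $\GL_n(\Z)$ embeds into $\SL_{n+1}(\Z)$, this proves (3). \qed

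\begin{remark}
For $k=1$ there is a smaller example. Triangulate the open disc by triangles that are uniformly bi-Lipschitz equivalent to equilateral triangles with sides comparable to the distance to the boundary. The barycentric coordinates satisfy Lemma \ref{lm4} with $\nu=3$. So Lemma \ref{lm5} applies to the cubic field $\Q(\cos(2\pi/7))$ and the group
$$G=\OO^4\rtimes(\Z^2\times\pi_1(\Sigma)).$$
The conjugacy class of $I$ in $G$ is $\{\varepsilon r:\varepsilon\in A,\ r\in R\}$. The only rational element of $A$ is $1$, so the integer matrices in this class form the non-recursive set $R$. Hence Theorem \ref{th1} holds for $k=1$ with a manifold of dimension $16$, namely a $12$-torus bundle over the product of $\Sigma$ and a $2$-torus.
\end{remark}

\end{document}
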